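\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\BB}{\mathcal B}

\begin{document}

\title{Simple characteristic quotients and growth sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

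\begin{abstract}
For every $n\geq2$ we construct continuum many infinite simple groups $S$ that are a quotient of the free group $F_n$ by exactly one normal subgroup. This subgroup is characteristic, and $S\times S$ needs more generators than $S$, which solves a problem of Wiegold and Wilson. More generally, the set of such normal subgroups can be any non-empty countable $\Out(F_n)$-set. This determines all growth sequences of finitely generated infinite simple groups.
\end{abstract}

\section{Introduction}

For a group $S$, let $d(S)$ be its rank, and let $\NN_n(S)$ be the set of normal subgroups $N$ of the free group $F_n$ with $F_n/N\cong S$. The group $\Out(F_n)$ permutes $\NN_n(S)$, and the fixed points are the characteristic subgroups in this set. Answering a question of Wiegold \cite[Question 6.45]{kourovka}, Coulon and Fournier-Facio \cite{CFF} constructed, for each $n\geq2$, continuum many infinite simple groups for which there is a fixed point. We show that the fixed point can be the whole set.

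\begin{theorem}[Corollary \ref{cor:unique}]\label{intro:unique}
For every $n\geq2$ there are continuum many, pairwise non-isomorphic, infinite simple groups $S$ with $\#\NN_n(S)=1$. They satisfy
\[
d(S)=n,\qquad d(S\times S)=n+1,\qquad \Out(S)\cong\Out(F_n),
\]
and any two generating $n$-tuples of $S$ are Nielsen equivalent.
\end{theorem}

The motivation comes from the \emph{growth sequence} $(d(S^p))_{p\geq1}$. In 1978 Wiegold and Wilson proved that $d(S^p)\leq d(S)+1$ for every finitely generated infinite simple group $S$ and every $p$ \cite{WW}. Whether the value $d(S)+1$ is ever attained was left open; see \cite{wiegold,obraztsov} and the account in \cite{CFF}. The equality $d(S^2)=d(S)+1$ holds exactly when $\NN_{d(S)}(S)$ is a single point. Wiegold posed two weaker problems, asking for a fixed point and for a transitive action on $\NN_n(S)$. The first is the one solved in \cite{CFF}. The second is \cite[Question 16.100]{kourovka}, stated for $n=2$; Garion and Glasner solved its analogue for $n\geq4$ \cite{GG}. Theorem \ref{intro:unique} solves the original problem, and with it both weaker ones, in every rank.

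\medskip

In fact the inequality of Wiegold and Wilson is the only constraint.

\begin{theorem}[Corollary \ref{cor:growth}]\label{intro:growth}
The growth sequences of finitely generated infinite simple groups are exactly the sequences
\[
(n,n,n,\dots)\qquad\text{and}\qquad(\underbrace{n,\dots,n}_{m},n+1,n+1,\dots),
\]
where $n\geq2$ and $m\geq1$.
\end{theorem}

Both theorems come from the following statement, which says that simplicity puts no restriction on the action of $\Out(F_n)$.

\begin{theorem}[Corollary \ref{cor:sets}]\label{intro:sets}
Let $n\geq2$ and let $\Omega$ be a non-empty countable $\Out(F_n)$-set. There are continuum many, pairwise non-isomorphic, infinite simple groups $S$ of rank $n$ such that $\NN_n(S)$ is isomorphic to $\Omega$, and every proper $n$-generated subgroup of $S$ is free.
\end{theorem}

The quotients in the main theorem of \cite{CFF} have rank $2$. We also show that every rank from $2$ to $n$ occurs among the simple characteristic quotients of $F_n$ (Corollary \ref{cor:ranks}). Simple groups of large rank were first obtained by Osin and Thom \cite{OT}, and a finitely generated simple group whose $2$-generated subgroups are free by Guba \cite{guba}.

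\medskip

As in \cite{CFF}, we make a subgroup characteristic by taking a normal closure in $\Aut(F_n)$. The new task is to control all generating tuples of the quotient, and for this we use explicit presentations in place of acylindrical hyperbolicity. The relators have the form used by Muranov \cite{muranov} to construct simple groups, and our estimate for diagrams adapts his. Tuples are handled by the graph minimization method of Arzhantseva and Ol'shanskii \cite{AO}, which Kapovich and Schupp applied to Nielsen equivalence in generic groups \cite{KS}.

These methods must be applied to all automorphic images of infinitely many relators at once. Kapovich \cite{kapovich} recently showed that small cancellation holds uniformly along the automorphic orbit of a random tuple of words. We need control between different automorphic images, and of the graphs in which they can be read. This is proved directly in Section \ref{s:words}. Section \ref{s:sc} contains the small cancellation arguments and Section \ref{s:construction} the construction. We deduce the theorems above in Section \ref{s:growth}, and close with two questions.

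\section{Words and automorphisms}\label{s:words}

Let $F=F_n$, with basis $X=\{x_1,\dots,x_n\}$ and $n\geq2$. We identify elements with reduced words, and write $|g|$ for the length and $\|g\|$ for the cyclically reduced length. For $\alpha\in\Aut(F)$ put $|\alpha|=\max_i|\alpha(x_i)|$. In this section, the constants in $O(\cdot)$ and the positive constants denoted by $c$ depend only on $n$.

We use labelled graphs and foldings as in \cite{stallings}. Labelled graphs are finite and connected, and the \emph{volume} is the number of edges. The \emph{rose} has one vertex and one loop for each letter of $X$. Suppose that all vertices of a graph, except perhaps a base vertex, have degree at least $2$. The base vertex and the vertices of degree at least $3$ cut it into \emph{topological edges}. If the rank is at most $n$, there are at most $3n$ of these.

\begin{proposition}\label{prop:words}
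There are a constant $C\geq1$ and a set $\BB\subset\Aut(F)$ of representatives of the outer classes, containing the identity, with the following property. Let $k,K\geq1$ be integers. For each sufficiently large integer $j$, called a \emph{level}, there are $u_{j,1},\dots,u_{j,k}\in F$ and numbers $\ell_j,L_j$, with $\ell_j\to\infty$ and $L_j/\ell_j\to\infty$, such that each word $U=\alpha(u_{j,t})$ with $\alpha\in\BB$ satisfies:
\begin{enumerate}[\upshape(1)]
\item $L_j|\alpha|\leq|U|\leq CL_j|\alpha|$.
\item A subword of $U$ of length at least $\ell_j|\alpha|$ has no other occurrence in the family of words $\beta(u_{j',t'})^{\pm1}$, indexed by $\beta\in\BB$, $j'$, $t'$ and the sign.
\item If a subword of $U$ of length at least $L_j|\alpha|/2$ labels a path in a folded graph of rank at most $n$ and volume at most $K\ell_j|\alpha|$, then this graph is the rose.
\end{enumerate}
\end{proposition}

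\subsection{Axes}

Let $T$ be the Cayley tree of $F$. For a line $\Lambda\subset T$, let $\pr_\Lambda$ be the projection to $\Lambda$, and let $\alpha\Lambda$ be the line joining the images under $\alpha$ of the ends of $\Lambda$. The inner automorphism $\ad_h$ acts on lines as translation by $h$.

We use bounded cancellation \cite{cooper}, \cite[Lemma 3.1]{BFH} in the following form. If a vertex $a$ lies on the geodesic between $\xi,\xi'\in F\cup\partial F$, then $\alpha(a)$ is within $n|\alpha|$ of the geodesic between $\alpha(\xi)$ and $\alpha(\xi')$. (Indeed, $\alpha$ is realized by subdividing the rose and performing fewer than $n|\alpha|$ folds, and each fold adds at most $1$ to the backtracking.) Hence, for a product $g_1\cdots g_p$ without cancellation,
\begin{equation}\label{eq:product}
|\alpha(g_1\cdots g_p)|\geq\sum_i|\alpha(g_i)|-2(p-1)n|\alpha|.
\end{equation}
A point within $n|\alpha|$ of all three sides of a tripod is within $n|\alpha|$ of its centre. So for every $\xi\in F\cup\partial F$ that is not an end of $\Lambda$,
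\begin{equation}\label{eq:projection}
\dist\big(\alpha(\pr_\Lambda\xi),\pr_{\alpha\Lambda}\alpha(\xi)\big)\leq n|\alpha|.
\end{equation}

Fix a positive word $z$ that begins and ends with $x_1$, is not a proper power, and contains $y^{12n+3}$ for every word $y$ of the form $x_i$ or $x_ix_{i'}$.

\begin{lemma}\label{lem:rep}
Every outer class contains an automorphism $\alpha$ such that $\alpha(z)$ is cyclically reduced and $|\alpha|\leq(|z|+1)\|\alpha(z)\|$.
\end{lemma}

\begin{proof}
Take any $\alpha$ in the class, and let $\mu$ be the maximum of $\|\alpha(y)\|$ over the words $y$ above. If two elements have disjoint axes, their product has translation length at least twice the distance between the axes. So the $\mu$-neighbourhoods of the axes of the $\alpha(x_i)$ meet pairwise, and therefore share a vertex. After conjugating this vertex to $1$, we have $|\alpha|\leq3\mu$.

Choose $y$ with $\|\alpha(y)\|=\mu$. The word $z^p$ is a product without cancellation of $2p+1$ factors, of which $p$ equal $y^{12n+3}$. By \eqref{eq:product},
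\[
|\alpha(z^p)|\geq p\big((12n+3)\mu-4n|\alpha|\big)\geq3p\mu.
\]
Thus $\|\alpha(z)\|\geq|\alpha|$. A further conjugation, by a word of length at most $|z||\alpha|/2$, makes $\alpha(z)$ cyclically reduced.
\end{proof}

Let $\BB$ consist of one such automorphism in each class, with the identity in the trivial class. For $\alpha\in\BB$, the numbers $|\alpha|$ and $\|\alpha(z)\|$ agree up to a bounded factor.

A \emph{$z$-axis} is the axis $E$ of an element $\alpha(z)$, with $\alpha\in\Aut(F)$. This element generates the stabilizer of $E$, and we call $\|\alpha(z)\|$ the \emph{period} of $E$. For a line $\Lambda$, let $\nu(\Lambda,E)\in[0,\infty]$ be the length of $\Lambda\cap E$ divided by the period of $E$.

\begin{lemma}\label{lem:nu}
Let $E$ be a $z$-axis.
\begin{enumerate}[\upshape(1)]
\item $\nu(\gamma\Lambda,\gamma E)=\nu(\Lambda,E)+O(1)$ for every line $\Lambda$ and every $\gamma\in\Aut(F)$.
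\item $\nu(E',E)=O(1)$ for every $z$-axis $E'\neq E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The action of $\Aut(F)$ on $z$-axes is transitive, and inner automorphisms preserve $\nu$. So we may assume that $E$ is the axis of $z$ and $\gamma\in\BB$. If $\Lambda$ and $E$ share an end, both sides are infinite. Otherwise, the length of $\Lambda\cap E$ is the distance between the projections to $E$ of the two ends of $\Lambda$. These lie within $|z|$ of vertices $z^s$ and $z^{s'}$. By \eqref{eq:projection}, the ends of $\gamma\Lambda$ project to $\gamma E$ within $O(\|\gamma(z)\|)$ of $\gamma(z)^s$ and $\gamma(z)^{s'}$. So both sides equal $|s-s'|+O(1)$.

(2) By (1) we may assume that $E'$ is the axis of $z$. In a free action on a tree, two distinct axes overlap in at most the sum of the translation lengths. Hence $\nu(E',E)\leq1+|z|$.
\end{proof}

\subsection{The words}

List the words $w$ of length $3$ for which $x_1wx_1$ is reduced as $w_3,\dots,w_{b+2}$, where $b$ is their number. Fix an integer $m$ that is large compared with the constants in the arguments below; those used to choose $m$ do not depend on it. At level $j$, put $m_j=m(b+3)^j$ and define the \emph{blocks}
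\[
B_e=z^{m_j}\,w_e\,z^{em_j}\,x_1z^{m_j}\,x_2z^{m_j}\cdots x_nz^{m_j},\qquad3\leq e\leq b+2.
\]
Let $M_j=\lfloor b^{j^2}/k\rfloor$. Taking an initial part of a de Bruijn sequence, choose a sequence $e_1,\dots,e_{kM_j}$ in $\{3,\dots,b+2\}$ in which no string of $j^2$ consecutive terms occurs twice. Write
\[
v_j=B_{e_1}\cdots B_{e_{kM_j}}=u_{j,1}\cdots u_{j,k},
\]
where each $u_{j,t}$ consists of $M_j$ blocks. There is no cancellation in these products.

Let $\Lambda_j$ be the oriented line through $1$ and $v_j$ that reads $\cdots zz\,v_j\,zz\cdots$. It consists of \emph{runs}, which are the displayed powers of $z$ with adjacent powers merged, and of \emph{separators} $w_e$ and $x_i$. The exponents of the runs are
\begin{equation}\label{eq:exponents}
\infty,\ e_1m_j,\ m_j,\dots,m_j,\ 2m_j,\ e_2m_j,\ m_j,\dots,m_j,\ 2m_j,\ \dots,\ \infty,
\end{equation}
with $n-1$ terms $m_j$ for each block. A finite exponent determines the level, and distinct exponents, of any levels, differ by at least $m$. Let $z_s$ be the conjugate of $z$ that translates forwards along the $s$-th run, and let $E_s$ be its axis.

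\begin{lemma}\label{lem:runs}
Let $\alpha\in\Aut(F)$.
\begin{enumerate}[\upshape(1)]
\item The $z$-axes $E$ with $\nu(\alpha\Lambda_j,E)\geq m/2$ are exactly the $\alpha E_s$, and $\nu(\alpha\Lambda_j,\alpha E_s)$ is within $O(1)$ of the exponent of the $s$-th run.
\item Up to errors of $O(1)$ periods at their ends, the segments $\alpha\Lambda_j\cap\alpha E_s$ follow each other along $\alpha\Lambda_j$ in the order of $s$. The element $\alpha(z_s)$ translates forwards along the $s$-th segment.
\item If $\alpha\in\BB$, then $\alpha$ sends the endpoints of the blocks into $\alpha\Lambda_j$, preserving their order, and for all vertices $a,a'$ of $\Lambda_j$,
\[
\dist(\alpha(a),\alpha(a'))\geq c|\alpha|\dist(a,a')-O(|\alpha|).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), Lemma \ref{lem:nu}(1) lets us assume $\alpha=1$. No separator lies in $\langle z\rangle$, so $E_s\neq E_{s+1}$. By Lemma \ref{lem:nu}(2), the segment $\Lambda_j\cap E_s$ therefore extends the $s$-th run by $O(1)$ at each end. Any other $z$-axis meets each run in length $O(1)$. It thus contains no run, and meets $\Lambda_j$ in length $O(1)$.

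For (2) and (3) we may assume $\alpha\in\BB$. For a vertex $a$ of $\Lambda_j$, let $\bar a$ be the projection of $\alpha(a)$ to $\alpha\Lambda_j$. Bounded cancellation gives $\dist(\alpha(a),\bar a)\leq n|\alpha|$. Applied to the ray of $\Lambda_j$ ending at a later vertex $a'$, it also shows that $\bar a$ precedes $\bar a'$ or lies within $n|\alpha|$ of it.

Since $\alpha(z)$ is cyclically reduced, the vertices that cut the $s$-th run into copies of $z$ are sent to points of $\alpha E_s$, one period apart. A run has at least $m$ periods, and $m\|\alpha(z)\|$ is much larger than $n|\alpha|$. So the segment spanned by these points lies in $\alpha\Lambda_j$, except for length at most $n|\alpha|$ at each end, and it points forwards. A separator moves $\bar a$ by at most $3|\alpha|$. Together with (1), this proves (2). The endpoint of a block lies at least $m$ periods inside a run, which gives the first part of (3). The inequality follows by adding the contributions of the runs: each separator costs $O(|\alpha|)$, and $[a,a']$ meets at most $\dist(a,a')/m+2$ separators.
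\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:words}]
Let $\alpha\in\BB$. By Lemma \ref{lem:runs}(3), the word $\alpha(v_j)$ is the concatenation without cancellation of the words $\alpha(B_{e_i})$. Each of these has length between $c_0m_j|\alpha|$ and $O(m_j|\alpha|)$, where $c_0>0$ depends only on $n$. Putting $L_j=c_0M_jm_j$ gives (1). Put $\ell_j=C_0j^2m_j$, where $C_0=O(1)$ is so large that every subword of $\alpha(v_j)$ of length at least $\ell_j|\alpha|$ contains the images of $j^2+2$ consecutive blocks. Then $\ell_j\to\infty$ and $L_j/\ell_j\to\infty$.

\medskip\noindent\emph{Proof of (2).}
View the subword as a segment $\sigma\subset\alpha\Lambda_j$. A second occurrence is a segment of some $\beta\Lambda_{j'}$, which an element $h\in F$ translates onto $\sigma$. Thus $\sigma\subset\beta'\Lambda_{j'}$, where $\beta'=\ad_h\circ\beta$. We show that $j=j'$ and $\alpha=\beta'$. This forces $\alpha=\beta$ and $h=1$, so the two occurrences coincide.

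Take $j^2+2$ consecutive blocks whose images lie in $\sigma$, and consider the runs that meet the middle $j^2$ of them. For these runs, $\alpha\Lambda_j\cap\alpha E_s$ lies in the interior of $\sigma$, so it equals $\beta'\Lambda_{j'}\cap\alpha E_s$. By Lemma \ref{lem:runs}(1), the axis $\alpha E_s$ is the $\beta'$-image of the axis of a run of $\Lambda_{j'}$. The two exponents differ by $O(1)$, so they are equal.

Consecutive runs are matched to consecutive runs. Indeed, a run of $\Lambda_{j'}$ between two matched ones gives a $z$-axis that meets $\sigma$ in at least $m/2$ periods, so it is matched as well. Hence a string in \eqref{eq:exponents} that covers $j^2$ blocks also occurs at level $j'$, forwards or backwards. It follows that $j=j'$. The string does not occur backwards, because a term $em_j$ with $e\geq3$ is always followed by $m_j$ and never preceded by it. By the choice of the $e_i$, it occurs in the same position. Therefore $\gamma=\beta'^{-1}\alpha$ fixes $z_s$ for each of the runs considered.

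All powers of $\gamma$ preserve the conjugacy class of $z$, so by Lemma \ref{lem:rep} they lie in finitely many outer classes. Thus $\gamma^p$ is inner for some $p\geq1$. It fixes two non-commuting elements $z_s,z_{s+1}$, so $\gamma^p=1$. Translate $\Lambda_j$, and conjugate $\gamma$ accordingly, so that the first run considered starts at $1$. Let $h_s$ be the initial vertex of the $s$-th run. Then $\gamma$ fixes $z$ and $h_szh_s^{-1}$, so $\gamma(h_s)=h_sz^{a_s}$ for some integer $a_s$. Now $h_s=\gamma^p(h_s)=h_sz^{pa_s}$ gives $a_s=0$. So $\gamma$ fixes $z$ and all these $h_s$, hence all separators between these runs. The separators include $x_1,\dots,x_n$, and so $\gamma=1$.

\medskip\noindent\emph{Proof of (3).}
Suppose that the graph is not the rose. View the subword as a segment $\sigma\subset\alpha\Lambda_j$, and embed the universal cover of the graph in $T$ so that the path lifts to $\sigma$. The deck group is a proper subgroup $H<F$ of rank at most $n$, and every vertex of $\sigma$ is within $K\ell_j|\alpha|$ of a coset $Hh$. Put $H'=\alpha^{-1}(H)$ and $\Xi=\alpha^{-1}(Hh)$.

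For large $j$, the segment $\sigma$ contains the images of at least $cM_j$ consecutive blocks. By \eqref{eq:projection} and Lemma \ref{lem:runs}(3), every endpoint of these blocks is within $O(K\ell_j)$ of the set $\pr_{\Lambda_j}\Xi$. Discard $O(Kj^2)$ blocks at both ends. We obtain a segment $\sigma'\subset\Lambda_j$ with the following properties: it contains at least $cM_j/2$ blocks, its endpoints are non-extreme points of $\pr_{\Lambda_j}\Xi$, and this set cuts it into pieces of length $O(K\ell_j)$.

The convex hull of $\Xi$ contains $\sigma'$. Its quotient by $H'$ is a folded graph $\Gamma$ of rank at most $n$, which is not the rose. We take the image of $\Xi$ as base vertex; all other vertices have degree at least $2$. A non-extreme point of $\pr_{\Lambda_j}\Xi$ either belongs to $\Xi$ or is a branch point of the hull. So the image of $\sigma'$ in $\Gamma$ is a union of topological edges of length $O(K\ell_j)$, and has $O(K\ell_j)$ vertices.

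We claim that from any vertex of $\Gamma$, at most $b-1$ of the $b$ blocks can be read. We have $\sum_v(\deg v-2)\leq2n-2$, and at most one vertex has degree $1$. Since $n\geq2$, at most one vertex has the full degree $2n$. If all blocks can be read from some vertex, then all words $w_e$ can be read from the vertex $v$ reached after $z^{m_j}$. Every reduced word of length $2$ that does not begin with $x_1^{-1}$ is a prefix of some $w_e$, and $v$ has an incoming edge labelled $x_1$. So $v$ has full degree, and so does the end of the edge labelled $x_i$ leaving $v$, for each $i$. These edges are therefore loops, and $\Gamma$ is the rose. This contradiction proves the claim.

Thus the number of strings of $j^2$ blocks that occur in $\sigma'$ is $O(K\ell_j(b-1)^{j^2})$. By the choice of the $e_i$, this number is at least $cM_j/2-j^2$. For large $j$ we obtain
\[
\Big(\frac b{b-1}\Big)^{j^2}=O\big(kKj^2(b+3)^j\big).
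\]
This fails once $j$ exceeds a bound that depends only on $n$, $k$ and $K$.
\end{proof}

\section{Small cancellation theory}\label{s:sc}

In this section $G$ is free on a countable alphabet, and each letter has a positive integer \emph{weight}. We write $|w|$ for the total weight of a word or a path, and measure the volume of a labelled graph by weight. We fix $n\geq2$ and $C\geq1$. The constants in $O(\cdot)$ depend only on $n$ and $C$, and $k$ is an integer that is sufficiently large in terms of $n$ and $C$.

\begin{definition}
A \emph{system} is a family $\RR$ of words, not necessarily reduced, of the form
\[
R=y\,U_1gU_1^{-1}\cdots U_kgU_k^{-1},
\]
where $y$, $g=g_R$ and the $U_t$ are reduced words depending on $R$, together with numbers $\ell_R,L_R>0$ such that:
\begin{enumerate}[(S1)]
\item $L_R\leq|U_t|\leq CL_R$, \ $k^2\ell_R\leq L_R$, \ and $|y|+k|g|\leq\ell_R/k$.
\item A subword of $U_t$ of weight at least $\ell_R$ has no other occurrence in the family of words $U_{t'}^{\pm1}$, taken over all members of $\RR$.
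\end{enumerate}
The subwords $U_t$ and $U_t^{-1}$ are the \emph{sides} of $R$ of \emph{index} $t$. The subwords $y$ and $g$ are its \emph{joints}. We write $N$ for the normal closure of $\RR$, and call the system \emph{non-degenerate} if no $g_R$ lies in $N$.
\end{definition}

\subsection{Pictures}

We work with pictures, the duals of van Kampen diagrams \cite{BP}. A \emph{picture} is a disc $D$ containing finitely many disjoint discs, the \emph{cells}, and finitely many disjoint \emph{arcs} with endpoints on the cells or on $\partial D$. Arcs are transversely oriented and labelled by letters, whose weights they inherit. Each cell $\Pi$ has a \emph{type} $R\in\RR$ and a sign. One reads $R$ around it, anticlockwise or clockwise according to the sign, and we put $|\Pi|=|R|$.

A word represents a product of $p$ conjugates of members of $\RR^{\pm1}$ if and only if it is the boundary word of a picture with $p$ cells. A picture is \emph{reduced} if no arc joins the same position of two cells of the same type and opposite signs. A picture with the fewest cells for its boundary word is reduced, and so is every subpicture of a reduced picture.

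Put $\delta=6(13+4C)/k$. We assume $\delta\leq1/6$.

\begin{lemma}\label{lem:picture}
Consider a reduced picture with $p$ cells over a system $\RR$. Suppose that no $g_R$ is a product of fewer than $p$ conjugates of members of $\RR^{\pm1}$.
\begin{enumerate}[\upshape(a)]
\item The arcs joining cells to $\partial D$ have total weight at least $(1-\delta)\sum_\Pi|\Pi|$.
\item The arcs joining a cell $\Pi$ to the sides of one other cell have total weight at most $\delta|\Pi|$. The same holds for the arcs joining $\Pi$ to one segment of $\partial D$ labelled by a subword of a side.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $p$. Since $1-\delta>2\delta$, the induction hypothesis gives:
\begin{itemize}
\item[$(*)$] A reduced picture with fewer than $p$ cells, whose boundary word is a product of at most two subwords of sides, has no cells.
\end{itemize}
Fix a cell $\Pi$ of type $R$, and write $\ell=\ell_R$ and $L=L_R$.

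\medskip\noindent\emph{Step 1: bands.}
Let $s$ be a side of $\Pi$. Let $s'$ be a side of any cell, or a boundary segment as in (b). A \emph{band} is a family of parallel arcs joining consecutive letters of $s$ to consecutive letters of $s'$. We claim that the arcs from $s$ to $s'$ form at most three bands.

Suppose first that $s\neq s'$. On the sphere, consecutive arcs from $s$ to $s'$ bound quadrilaterals. Discard the one, if any, that runs along the part of $\partial\Pi$ outside $s$, the analogous one for $s'$, and the one containing the exterior of $D$. Each remaining quadrilateral is a subpicture that omits $\Pi$ and is bounded by subwords of $s$ and $s'$. It has no cells by $(*)$. No arc crosses it from $s$ to $s'$, and both subwords are reduced, so both are empty. This proves the claim in this case.

An arc from $s$ to itself cuts off a region along $s$. By $(*)$, and since $s$ is reduced, this region must contain the exterior of $D$. So these arcs are nested, and the same argument applies.

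Call an arc a \emph{twin} if its two ends are copies of the same letter of the same word $U_t$ of the same member of $\RR$. By (S2), a band of weight at least $\ell$ consists of twins.

\medskip\noindent\emph{Step 2: twins.}
We claim that the twins from $\Pi$ to one given cell, or to one given boundary segment, involve at most two indices $t$. Their weight is then at most $4CL$. For a boundary segment only one index is involved.

Let $\Pi'\neq\Pi$ be a cell of type $R$. If the signs are opposite, a twin joins the same position of the two cells, which is excluded. If the signs agree, three twins with distinct indices would have the same cyclic order around $\Pi$ and around $\Pi'$. This is impossible in the plane.

A twin from $\Pi$ to itself, of index $t$, divides $\partial\Pi$ into two segments. One is labelled $Vg^{\pm1}V^{-1}$, where $V$ is a suffix of $U_t$. The twin bounds a subpicture with one of the two segments. This subpicture has fewer than $p$ cells, so by hypothesis it is bounded by the other segment, which contains all sides of other indices. A twin from $\Pi$ to itself of another index would lie in this subpicture. It would then cut off its own copy of $g$, which we have just excluded. This proves the claim.

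\medskip\noindent\emph{Step 3: counting.}
The arcs from the sides of $\Pi$ to the sides of one cell, or to one boundary segment, weigh at most $3(2k)^2\ell+4CL\leq(12+4C)L$. The joints of $\Pi$ weigh at most $L$. Since $|\Pi|\geq2kL$, these two amounts add up to at most $\delta|\Pi|/12$. This proves (b).

Join two distinct cells by an edge if some arc connects them. The resulting simple graph is planar, so we can order the cells in such a way that each has at most five later neighbours. Charge to $\Pi$ the arcs ending on its joints, and the arcs from its sides to the sides of itself or of a later neighbour. Every arc with both ends on cells is charged, and the charge of $\Pi$ is at most $\delta|\Pi|/2$. Each such arc accounts for two letters of cells, and (a) follows.
\end{proof}

For a non-degenerate system, Lemma \ref{lem:picture} and $(*)$ hold with no bound on the number of cells.

\begin{corollary}\label{cor:independent}
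Let $\RR$ be a non-degenerate system.
\begin{enumerate}[\upshape(1)]
\item No member of $\RR$ lies in the normal closure of the others.
\item Let $U$ and $U'$ be sides of $R$ and $R'$. If $U'=hUh^{-1}$ in $G/N$ and $6|h|\leq L_R-\ell_R$, then $R=R'$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Otherwise, take a reduced picture over $\RR\setminus\{R\}$ with boundary word $R$, and close it up with a cell of type $R$. This gives a reduced picture with at least one cell and empty boundary word, against Lemma \ref{lem:picture}(a).

(2) Take a reduced picture with boundary word $hUh^{-1}U'^{-1}$. Lemma \ref{lem:picture} gives $(1-3\delta)\sum|\Pi|\leq2|h|$. So the letters of $U$ joined to cells or to $h^{\pm1}$ weigh at most $6|h|$. By $(*)$, no arc joins $U$ to itself, and the arcs from $U$ to $U'$ form a single band. Its weight is at least $\ell_R$, so (S2) applies.
\end{proof}

\subsection{Subgroups of small rank}

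The \emph{core} of a finitely generated subgroup of $G$ is the folded graph without vertices of degree $1$ that represents its conjugacy class.

\begin{theorem}\label{thm:subgroups}
Let $\RR$ be a non-degenerate system, let $r\leq n$, and let $\phi\colon F_r\to G/N$ be a homomorphism. Choose a lift $\psi\colon F_r\to G$ for which the core $\Gamma$ of $\psi(F_r)$ has the least volume. Then one of the following holds.
\begin{enumerate}[\upshape(1)]
\item $\psi(F_r)\cap N=\{1\}$.
\item For some $R\in\RR$, a subword of a side of $R$, of weight at least $L_R/2$, labels a path in a subgraph of $\Gamma$ of volume at most $39nk\ell_R$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that both fail. Then some non-trivial reduced loop in $\Gamma$ has its label in $N$. Take a reduced picture with this boundary word.

\medskip\noindent\emph{Step 1: an innermost cell.}
Call a cell $\Pi$ \emph{exposed} if its arcs to $\partial D$ weigh at least $(1-3\delta)|\Pi|$. By Lemma \ref{lem:picture}(a), every reduced picture with a cell has an exposed cell. The \emph{span} of an exposed cell is the subword of the boundary word from the first to the last letter joined to it. Choose an exposed cell $\Pi$ with minimal span. Let $\ell$ and $L$ be the parameters of its type, and view its span as a reduced path $\rho$ in $\Gamma$.

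The letters of $\Pi$ that are not joined to $\partial D$ weigh at most $3\delta|\Pi|=O(L)$. Going around $\Pi$ between its two extreme arcs, we see that
\begin{equation}\label{eq:shortcut}
\text{the label of $\rho$ equals in $G/N$ a word of weight $O(L)$.}
\end{equation}
On the other hand, $|\rho|\geq(1-3\delta)|\Pi|\geq kL$.

Two consecutive arcs from $\Pi$ to $\rho$ bound a subpicture, which we call a \emph{gap}. Its boundary consists of a subpath $\rho_i$ of $\rho$ and a segment $s_i$ of $\partial\Pi$. By minimality, no cell in a gap is exposed. No arc joins $\rho_i$ to itself: since $\rho_i$ is reduced, such an arc would cut off a subpicture with a cell, and hence with an exposed cell. So every letter of $\rho_i$ is joined to a cell of the gap. Thus $|\rho_i|\leq a_i$, where $a_i$ is the total weight of the cells in the gap.

These cells send weight at least $(1-\delta)a_i$ to $\rho_i\cup s_i$. At most $(1-3\delta)a_i$ of it goes to $\rho_i$, and by Lemma \ref{lem:picture}(b) at most $\delta a_i$ goes to sides of $\Pi$. So the joints of $\Pi$ receive at least $\delta a_i$ along $s_i$. This has two consequences. First, $\sum|\rho_i|\leq\sum a_i\leq\ell/(k\delta)\leq\ell$. Second, if $s_i$ lies within a side, then the gap has no cells, so $\rho_i$ and $s_i$ are both empty.

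It follows that the arcs from each side of $\Pi$ to $\rho$ form at most one band, except that one side may carry two, at the two ends of $\rho$. So $\rho$ contains disjoint subpaths $V_1,\dots,V_h$, with $h\leq2k+1$, that copy disjoint subwords of sides of $\Pi$ in their cyclic order. The rest of $\rho$ weighs at most $2\ell$. The $V_a$ cover all of the sides except for weight $O(L)$, so only $O(1)$ of them weigh less than $L/2$. Since each weighs at most $CL$,
\begin{equation}\label{eq:large}
\text{a subpath of $\rho$ containing no $V_a$ of weight $\geq L/2$ has weight $O(L)$.}
\end{equation}

\medskip\noindent\emph{Step 2: repetitions.}
Let $J$ be a segment of a topological edge of $\Gamma$. We claim that $\rho$ crosses $J$ at most twice if $|J|>13k\ell$, and at most once if $|J|>(4C+1)L$.

Consider two or three crossings of $J$. Cut $J$ at every point that corresponds to an endpoint of some $V_a$ in one of them. This gives at most $12k+7$ pieces. Call a piece \emph{good} if it weighs at least $\ell$ and lies within some $V_a$ in each of these crossings. The other pieces weigh at most $(12k+7)\ell+2\ell\leq13k\ell\leq L$ in total. By (S2), the label of a good piece occurs up to inversion in just two places in the sides of $\Pi$. These lie in the two sides of one index, and the two occurrences are mutually inverse. So three crossings are impossible when there is a good piece, which proves the first claim.

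If $|J|>(4C+1)L$ and there are two crossings, then the good pieces weigh more than $4CL$. They therefore involve three distinct indices, say $t_1,t_2,t_3$ in the order of the first crossing. The second crossing is in the opposite direction. Going once around $\Pi$, we thus meet sides with indices $t_1,t_2,t_3,t_3,t_2,t_1$. This is impossible, as the two sides of index $t_2$ are separated only by a joint.

\medskip\noindent\emph{Step 3: shortening.}
Call a topological edge \emph{long} if it weighs more than $13k\ell$, and \emph{short} otherwise. The short edges have total volume at most $39nk\ell$. Since (2) fails, \eqref{eq:large} shows that every subpath of $\rho$ within the short edges has weight $O(L)$.

Cut $\rho$ into \emph{passages} at the ends of topological edges. By Step 2, at most $6n+2$ passages lie in long edges. As $|\rho|\geq kL$, one of them weighs at least $kL/(6n+2)-O(L)$. Any other passage in the same edge overlaps it in an initial or a terminal segment, and this overlap weighs $O(L)$ by Step 2. Removing the overlaps, we can write $\rho=\rho'J\rho''$, where $J$ is a segment of a topological edge, the paths $\rho'$ and $\rho''$ use no edge of $J$, and
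\[
|J|\geq\frac{kL}{6n+2}-O(L).
\]

Delete the interior of $J$ from $\Gamma$, and attach a new path $\tau$ with the same endpoints as $\rho$, labelled by a non-empty word as in \eqref{eq:shortcut}. Since $k$ is large, the resulting graph $\Gamma'$ has smaller volume than $\Gamma$. Map $\Gamma$ to $\Gamma'$ by the identity outside $J$, and send $J$ to $\rho'^{-1}\tau\rho''^{-1}$. This map preserves labels modulo $N$. It sends $\rho$ to a path homotopic to $\tau$, so it is surjective on fundamental groups. Composing with it, and conjugating, we obtain a lift of $\phi$ whose image is represented by $\Gamma'$. Folding and pruning do not increase volume, so this contradicts the choice of $\psi$.
\end{proof}

\section{Simple characteristic quotients}\label{s:construction}

\begin{theorem}\label{thm:general}
Let $I$ be a non-empty countable set, and let $(n_i)_{i\in I}$ be a bounded family of integers with minimum $n\geq2$. For each $i$, let $\Phi_i$ be a copy of $F_{n_i}$ and let $O_i\leq\Out(\Phi_i)$ be a subgroup. There are continuum many, pairwise non-isomorphic, infinite simple groups $S$, with epimorphisms $\pi_i\colon\Phi_i\to S$, such that:
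\begin{enumerate}[\upshape(1)]
\item $d(S)=n$, and every proper $n$-generated subgroup of $S$ is free.
\item The stabilizer of $N_i=\ker\pi_i$ in $\Out(\Phi_i)$ is $O_i$.
\item The subgroups $N_i$ with $n_i=n$ form a set of representatives for the orbits of $\Out(F_n)$ on $\NN_n(S)$.
\item The induced homomorphism $\ast_{i\in I}O_i\to\Out(S)$ is an isomorphism.
\end{enumerate}
\end{theorem}

For Theorem \ref{intro:unique} one only needs the case where $I$ is a point and $O_i=\Out(F_n)$. In that case, the groups defined below are $A=\Aut(F_n)$ and $G=F_n$, and all weights equal $1$.

\subsection{The construction}

Let $C$ be the largest of the constants that Proposition \ref{prop:words} gives for the finitely many ranks $n_i$. Choose $k$ as in Section \ref{s:sc}, put $K=39nk$, and apply the proposition in each of these ranks. We keep only levels $j$ that are large enough for all these ranks and satisfy $k^2\ell_j\leq L_j$. The symbols $\BB$, $u_{j,t}$, $\ell_j$ and $L_j$ refer to the group $\Phi_i$ under discussion, whose basis we denote by $X_i$.

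Let $A_i\leq\Aut(\Phi_i)$ be the preimage of $O_i$, and identify $\Phi_i$ with the group of inner automorphisms in $A_i$. Put
\[
A=\ast_{i\in I}A_i,\qquad Q=\ast_{i\in I}O_i,\qquad G=\ker(A\to Q).
\]
If $q\in Q$ has normal form $o_1\cdots o_h$, let $\alpha_1,\dots,\alpha_h$ be the representatives of its syllables in $\BB$, and put
\[
\tilde q=\alpha_1\cdots\alpha_h\in A,\qquad\omega(q)=|\alpha_1|\cdots|\alpha_h|.
\]
Let $Q_i$ be the set of elements of $Q$ whose normal form does not end in $O_i$, including the identity.

Consider the Bass--Serre tree of $A$, with vertex set $A\sqcup\bigsqcup_iA/A_i$. Its quotient by $G$ is the corresponding tree for $Q$. The vertices $\tilde q$ and $\tilde qA_i$ span a lift of the latter tree, and edge stabilizers are trivial. Hence $G$ is the free product of the groups $\tilde q\Phi_i\tilde q^{-1}$, for $i\in I$ and $q\in Q_i$. So $G$ is free on the union of the alphabets
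\[
X_{q,i}=\tilde qX_i\tilde q^{-1},\qquad i\in I,\ q\in Q_i.
\]
We give each letter of $X_{q,i}$ the weight $\omega(q)$.

Given any $q\in Q$ and $i\in I$, we can write uniquely $\tilde q=\tilde q'\alpha$ with $q'\in Q_i$ and $\alpha\in\BB\cap A_i$. Then $\omega(q)=\omega(q')|\alpha|$, and for $w\in\Phi_i$,
\begin{equation}\label{eq:spelling}
\tilde qw\tilde q^{-1}\text{ is the word $\alpha(w)$ written in the alphabet }X_{q',i}.
\end{equation}
In particular, its weight is at most $\omega(q)|w|$.

\medskip

Fix an infinite set $\Sigma$ of levels. Enumerate the triples $(i,g,y)$ with $i\in I$, $g\in\Phi_i$ and $y\in\bigcup_{i'}X_{i'}$, and treat them in turn. If $g$ lies in the normal closure in $A$ of the relators chosen so far, do nothing. Otherwise, choose a level $j\in\Sigma$ that has not yet been used, such that $\ell_j\geq k(1+k|g'|)$ whenever $g'$ is the second entry of this triple or of an earlier one. Then add the relator
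\begin{equation}\label{eq:relator}
r_j=y\,u_{j,1}gu_{j,1}^{-1}\cdots u_{j,k}gu_{j,k}^{-1},\qquad\text{where }u_{j,t}\in\Phi_i.
\end{equation}
We say that the level $j$ is \emph{used in $\Phi_i$}. Let $N\leq G$ be the normal closure in $A$ of all the $r_j$. Put $S=G/N$, and let $\pi_i\colon\Phi_i\to S$ be the natural map.

For $q\in Q$, let $R_{q,j}$ be the word obtained from \eqref{eq:relator} by replacing each of $y$, $g$ and $u_{j,t}$ by the reduced word for its conjugate under $\tilde q$. Give it the parameters $\omega(q)\ell_j$ and $\omega(q)L_j$. Let $\RR$ be the family of all these words. Every element of $A$ lies in some coset $G\tilde q$, so $N$ is the normal closure of $\RR$ in $G$.

\begin{lemma}\label{lem:system}
The family $\RR$ is a non-degenerate system, and $N$ contains no letter of any $X_i$.
\end{lemma}

\begin{proof}
Condition (S1) follows from \eqref{eq:spelling}, Proposition \ref{prop:words}(1) and the choice of levels. Sides written in different alphabets have no common letter. The sides written in $X_{q',i}$ are the words $\alpha(u_{j,t})^{\pm1}$, with $\alpha\in\BB\cap A_i$ and $j$ used in $\Phi_i$, and each pair $(\alpha,j)$ comes from exactly one member of $\RR$. So (S2) follows from Proposition \ref{prop:words}(2).

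Suppose that some $g_R$ is a product of $p$ conjugates of members of $\RR^{\pm1}$, with $p$ minimal over all $R$. Write $R=R_{q,j}$. Conjugation by $\tilde q^{-1}$ permutes the $G$-conjugacy classes of the members of $\RR$. So the element $g$ of \eqref{eq:relator} is also such a product, and is the boundary word of a reduced picture with $p$ cells. By Lemma \ref{lem:picture}(a), each cell weighs at most $2|g|$. But the members of $\RR$ that come from this triple or from a later one weigh more than $2|g|$. So $g$ lies in the normal closure of the earlier relators, contrary to the construction.

Likewise, a word of weight $1$ in $N$ would bound a picture with a cell of weight at most $2$, and there is no such relator.
\end{proof}

\begin{lemma}\label{lem:simple}
The maps $\pi_i$ are surjective, and $S$ is simple.
\end{lemma}

\begin{proof}
Let $g\in\Phi_i\setminus N$; such elements exist by Lemma \ref{lem:system}. Every triple $(i,g,y)$ produces a relator. So the normal closure of $\pi_i(g)$ in $\pi_i(\Phi_i)$ contains $\pi_{i'}(\Phi_{i'})$ for every $i'$. Hence the groups $\pi_i(\Phi_i)$ all coincide, and they are simple. This common subgroup is normalized by every $A_i$, so it is normal in $A/N$. Since $G$ is the normal closure of the $\Phi_i$ in $A$, it equals $S$.
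\end{proof}

\subsection{Generating tuples}

The group $A$ acts on $S$ by conjugation. We denote by $\chi_a$ the automorphism induced by $a\in A$.

\begin{lemma}\label{lem:tuples}
Let $r\leq n$ and let $\phi\colon F_r\to S$ be a homomorphism whose image is not free. Then $r=n$, and $\phi=\chi_a\circ\pi_i\circ\theta$ for some $a\in A$, some $i$ with $n_i=n$, and some isomorphism $\theta\colon F_n\to\Phi_i$.
\end{lemma}

\begin{proof}
Let $\psi$ and $\Gamma$ be as in Theorem \ref{thm:subgroups}. Subgroups of $G$ are free, so the second alternative holds. The path that it provides covers a connected subgraph $\Gamma_0\subset\Gamma$ of rank at most $n$, labelled in a single alphabet $X_{q',i}$. Divide all weights by $\omega(q')$. By \eqref{eq:spelling} and Proposition \ref{prop:words}(3), the graph $\Gamma_0$ is the rose on $X_{q',i}$.

Thus $n_i\leq\operatorname{rank}\Gamma\leq r\leq n$, and equality holds throughout. As $\Gamma$ has no vertex of degree $1$, it equals $\Gamma_0$. So $\psi$ maps $F_n$ onto a conjugate of $\Phi_i$ in $A$. It does so isomorphically, because $F_n$ is Hopfian.
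\end{proof}

The next lemma will distinguish the kernels.

\begin{lemma}\label{lem:detect}
Let $j$ be any level, and let $r\in\Phi_i$ have the form \eqref{eq:relator}, with $y\in X_i$, $g\in\Phi_i$ and $\ell_j\geq k(1+k|g|)$. Let $\alpha\in\BB$. If $\alpha(r)\in N_i$ and $\alpha(g)\notin N_i$, then $j$ is used in $\Phi_i$ and $\alpha\in A_i$.
\end{lemma}

\begin{proof}
Suppose not. Then the words $\alpha(u_{j,t})$ in the alphabet $X_i$ are not among the sides of $\RR$. Add to $\RR$ the word built from $\alpha(y)$, $\alpha(g)$ and these words, with parameters $|\alpha|\ell_j$ and $|\alpha|L_j$. By Proposition \ref{prop:words}, the result is a system. Its normal closure is still $N$, so it is non-degenerate. The new member lies in the normal closure of the others, which contradicts Corollary \ref{cor:independent}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The group $S$ is simple, so it is not free. Lemmas \ref{lem:simple} and \ref{lem:tuples} now give (1). In particular $S$ is torsion-free, and hence infinite. Lemma \ref{lem:tuples} also shows that every member of $\NN_n(S)$ lies in the orbit of some $N_i$ with $n_i=n$.

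By construction $A_i$ preserves $N_i$. Conversely, suppose that $n_i=n_{i'}$, identify $\Phi_i$ with $\Phi_{i'}$, and suppose that $\alpha(N_i)=N_{i'}$ for some $\alpha\in\BB$. Take $x\in X_i$. The triple $(i,x,x)$ produces a relator $r_j\in N_i$, and $x\notin N_i$. By Lemma \ref{lem:detect}, the level $j$ is used in $\Phi_{i'}$ and $\alpha\in A_{i'}$. Each level is used at most once, so $i=i'$. This proves (2) and (3).

For (4), fix $i$ with $n_i=n$ and let $\chi\in\Aut(S)$. Lemma \ref{lem:tuples} gives $\chi\circ\pi_i=\chi_a\circ\pi_{i'}\circ\theta$. Comparing kernels, we get $i'=i$ and $\theta\in A_i$, so $\chi=\chi_{a\theta}$. Thus $Q\to\Out(S)$ is surjective. Now suppose that $\tilde q$ acts on $S$ as conjugation by some $h\in G$. For each used level $j$, the first side of $R_{q,j}$ equals $hu_{j,1}h^{-1}$ in $S$. For large $j$, Corollary \ref{cor:independent}(2) gives $R_{q,j}=R_{1,j}$ as members of the family, so $q=1$.

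Finally, let $\Sigma$ range over continuum many infinite sets of levels with pairwise finite intersections. Let $\Sigma\neq\Sigma'$ be two of them, with kernels $N_i$ and $N_i'$, where $n_i=n$. Infinitely many triples $(i,g,y)$ have $y\in X_i$ and $g\notin N_i$. One of them produces a relator $r_j\in N_i$ with $j\notin\Sigma'$. If $N_i=N_i'$, this contradicts Lemma \ref{lem:detect} for the construction with $\Sigma'$. So we obtain continuum many normal subgroups of $F_n$. A countable group is the image of only countably many homomorphisms from $F_n$, so the quotients fall into continuum many isomorphism classes.
\end{proof}

\section{Growth sequences}\label{s:growth}

\begin{corollary}\label{cor:sets}
For every $n\geq2$ and every non-empty countable $\Out(F_n)$-set $\Omega$, there are continuum many, pairwise non-isomorphic, infinite simple groups $S$ of rank $n$ such that $\NN_n(S)\cong\Omega$ and all proper $n$-generated subgroups of $S$ are free.
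\end{corollary}

\begin{proof}
Write $\Omega=\bigsqcup_{i\in I}\Out(F_n)/O_i$, and apply Theorem \ref{thm:general} with all $n_i=n$.
\end{proof}

The link with direct powers is the following observation, which goes back to Hall \cite{hall}.

\begin{lemma}\label{lem:hall}
Let $S$ be a non-abelian simple group. Then $d(S^p)\leq n$ if and only if $\#\NN_n(S)\geq p$.
\end{lemma}

\begin{proof}
The coordinates of an epimorphism $F_n\to S^p$ have distinct kernels. Conversely, let $N_1,\dots,N_p\in\NN_n(S)$ be distinct, and put $M=N_1\cap\dots\cap N_{p-1}$. By induction, $F_n/M\cong S^{p-1}$. The only maximal normal subgroups of $S^{p-1}$ are the kernels of the coordinates, so $N_p$ does not contain $M$. Hence $MN_p=F_n$, and $F_n/(M\cap N_p)\cong S^p$.
\end{proof}

\begin{corollary}\label{cor:growth}
A sequence is the growth sequence of a finitely generated infinite simple group if and only if, for some $n\geq2$ and $1\leq m\leq\infty$, its $p$-th term is $n$ for $p\leq m$ and $n+1$ for $p>m$.
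\end{corollary}

\begin{proof}
Let $S$ be an infinite simple group of finite rank $n$; then $n\geq2$. By the theorem of Wiegold and Wilson \cite{WW}, we have $n\leq d(S^p)\leq n+1$ for all $p$. By Lemma \ref{lem:hall}, the growth sequence has the stated form with $m=\#\NN_n(S)$. Every pair $(n,m)$ occurs, by Corollary \ref{cor:sets} applied to a trivial action on $m$ points.
\end{proof}

\begin{corollary}\label{cor:unique}
For every $n\geq2$, there are continuum many, pairwise non-isomorphic, infinite simple groups $S$ with $\#\NN_n(S)=1$, $d(S)=n$, $d(S^2)=n+1$ and $\Out(S)\cong\Out(F_n)$, in which all generating $n$-tuples are Nielsen equivalent.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:general} with a single factor $F_n$ and the full group $\Out(F_n)$. The value of $d(S^2)$ follows as in Corollary \ref{cor:growth}. Two epimorphisms $F_n\to S$ have the same kernel, so they differ by an automorphism of $S$. By Theorem \ref{thm:general}(4), this automorphism lifts to $F_n$. So the corresponding tuples are Nielsen equivalent.
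\end{proof}

\begin{corollary}\label{cor:ranks}
For all $2\leq r\leq n$, the group $F_n$ has continuum many, pairwise non-isomorphic, infinite simple characteristic quotients of rank exactly $r$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:general} with two factors, of ranks $r$ and $n$, and their full outer automorphism groups.
\end{proof}

\section{Outlook}

None of the groups constructed here is finitely presentable. Indeed, $N_i$ contains infinitely many members of $\RR$, so by Corollary \ref{cor:independent}(1) it is not the normal closure of a finite set. Our results thus leave open the question of Coulon and Fournier-Facio on finitely presented infinite simple characteristic quotients \cite{CFF}. They also suggest the following one.

\begin{question}
Is there a finitely presented infinite simple group whose growth sequence is not constant?
\end{question}

The construction of \cite{CFF} applies to many groups other than free groups, whereas ours depends on foldings of graphs.

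\begin{question}
Let $H$ be a torsion-free non-elementary hyperbolic group. Is there an infinite simple group $S$ such that $H/N\cong S$ for exactly one normal subgroup $N$ of $H$?
\end{question}

\footnotesize
\begin{thebibliography}{BFH97}

\bibitem[AO96]{AO}
G.~N. Arzhantseva and A.~Yu. Ol'shanskii, \emph{Generality of the class of groups in which subgroups with a lesser number of generators are free}, Math. Notes \textbf{59} (1996), 350--355.

\bibitem[BFH97]{BFH}
M.~Bestvina, M.~Feighn, and M.~Handel, \emph{Laminations, trees, and irreducible automorphisms of free groups}, Geom. Funct. Anal. \textbf{7} (1997), 215--244.

\bibitem[BP93]{BP}
W.~A. Bogley and S.~J. Pride, \emph{Calculating generators of $\pi_2$}, Two-dimensional homotopy and combinatorial group theory, London Math. Soc. Lecture Note Ser., vol.~197, Cambridge Univ. Press, 1993, pp.~157--188.

\bibitem[CFF]{CFF}
R.~Coulon and F.~Fournier-Facio, \emph{Infinite simple characteristic quotients}, arXiv:2312.11684.

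\bibitem[Coo87]{cooper}
D.~Cooper, \emph{Automorphisms of free groups have finitely generated fixed point sets}, J. Algebra \textbf{111} (1987), 453--456.

\bibitem[GG13]{GG}
S.~Garion and Y.~Glasner, \emph{Highly transitive actions of $\Out(F_n)$}, Groups Geom. Dyn. \textbf{7} (2013), 357--376.

\bibitem[Gub86]{guba}
V.~S. Guba, \emph{A finitely generated simple group with free $2$-generated subgroups}, Siberian Math. J. \textbf{27} (1986), 670--684.

\bibitem[Hal36]{hall}
P.~Hall, \emph{The Eulerian functions of a group}, Quart. J. Math. Oxford Ser. \textbf{7} (1936), 134--151.

\bibitem[Kap26]{kapovich}
I.~Kapovich, \emph{Small cancellation stability and isomorphism rigidity for generic finitely presented groups}, arXiv:2608.17238.

\bibitem[KM]{kourovka}
E.~I. Khukhro and V.~D. Mazurov, \emph{Unsolved problems in group theory. The Kourovka notebook}, arXiv:1401.0300.

\bibitem[KS05]{KS}
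I.~Kapovich and P.~Schupp, \emph{Genericity, the Arzhantseva--Ol'shanskii method and the isomorphism problem for one-relator groups}, Math. Ann. \textbf{331} (2005), 1--19.

\bibitem[Mur07]{muranov}
A.~Muranov, \emph{Finitely generated infinite simple groups of infinite commutator width}, Internat. J. Algebra Comput. \textbf{17} (2007), 607--659.

\bibitem[Obr93]{obraztsov}
V.~N. Obraztsov, \emph{Growth sequences of $2$-generator simple groups}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{123} (1993), 839--855.

\bibitem[OT13]{OT}
D.~Osin and A.~Thom, \emph{Normal generation and $\ell^2$-Betti numbers of groups}, Math. Ann. \textbf{355} (2013), 1331--1347.

\bibitem[Sta83]{stallings}
J.~R. Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983), 551--565.

\bibitem[Wie88]{wiegold}
J.~Wiegold, \emph{Is the direct square of every $2$-generator simple group $2$-generator?}, Publ. Math. Debrecen \textbf{35} (1988), 207--209.

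\bibitem[WW78]{WW}
J.~Wiegold and J.~S. Wilson, \emph{Growth sequences of finitely generated groups}, Arch. Math. (Basel) \textbf{30} (1978), 337--343.

\end{thebibliography}

\end{document}
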